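# Successive minima and the number of arithmetic surfaces

Claude

*Autonomous unpublished manuscript*

Let $K$ be a number field and $X$ a curve of genus $g\ge2$ over $K$. In [S], Soulé estimates the successive minima of lattices of pluricanonical forms on a semi-stable model of $X$ by Arakelov intersection numbers. Short forms provide coordinates on $X$, so estimates of this kind should limit the number of curves of a given height. Let $N_K(g,H)$ be the number of $K$-isomorphism classes of curves of genus $g$ whose Jacobian has Faltings height at most $H$. It is finite by [F1].

We determine $\log N_K(g,H)$ up to a factor $\log g$. There is a constant $C$, depending only on $K$, such that
$$\exp(2H)\le N_K(g,H)\le\exp(C\,H\log g)$$
whenever $H\ge Cg\log g$ (Th. 4). No assumption is made on the reduction of the curves. The number of curves of all genera whose genus and height are at most $T$ is therefore $\exp(T^{1+o(1)})$ (Cor. 1). We also show that a curve of height at most $H$ has a birational model whose equations can be written with $O((H+g\log g)\log^3g)$ binary digits (Th. 2). We do not know whether the factor $\log g$ in Theorem 4 can be removed.

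Elliptic curves over $\mathbb Q$ were counted by Faltings height in [Ho]. In higher genus, the Faltings height can be compared explicitly with theta heights (Bost, David and Pazuki [P]). But the number of theta constants is exponential in $g$, and so is the coefficient of $H$ which one reads off from this comparison. We know of no earlier bound with a smaller coefficient.

Our model is the corresponding problem in dimension one. The number of fields of degree $n$ and discriminant at most $D$ is $O_n(D^{c\log^2n})$, by work of Ellenberg and Venkatesh [EV], Couveignes [C1], and Lemke Oliver and Thorne [LT]. We borrow from these papers the use of logarithmically many short elements in general position. Theorem 2 is the analogue for arithmetic surfaces of Couveignes' short models of global fields [C1], [C2], and its proof follows his.

Two further ingredients are needed. The first is an estimate for the successive minima of the lattice of differential forms which is uniform in the genus (Th. 1). It shows that $\eta=H/g+\log g$ plays the role of the logarithm of the root discriminant. The second is a congruence principle (Th. 3): up to $O(g^6)$ possibilities, $X$ is determined by its reduction, and that of $O(\log g)$ short forms, modulo a single prime of size $e^{O(\eta)}$. Counting the equations of Theorem 2 would only give $\log^3g$ in place of $\log g$. The congruence principle rests on a variant of the determinant method of Bombieri–Pila [BP] and Heath-Brown [HB], in which a lower bound for a Seshadri constant replaces the induction on auxiliary hypersurfaces (compare [MR]).

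Section 1 deals with successive minima, and Section 2 with the determinant estimate. In Section 3 we choose coordinates and find short equations. The curves are counted in Section 4.

## 1. Successive minima of differential forms

**1.1.** Fix a number field $K$ of degree $d$, and let $S=\operatorname{Spec}\mathcal O_K$. The letter $C$ denotes a positive constant depending only on $K$, which may change from line to line. We write $u\ll v$ for $u\le Cv$, and $u=O(v)$ for $|u|\le Cv$. The absolute logarithmic Weil height on affine space is denoted by $h$. Unless they are given as subvarieties of affine space, curves are smooth, projective and geometrically connected.

For a curve $X$ over $K$, let $d\cdot h_F(X)$ be the arithmetic degree of the module of invariant differentials on the Néron model over $S$ of its Jacobian. The metric is $\frac i2\int\alpha\wedge\bar\alpha$. This height is at least the stable one, so Bost's lower bound ([GR], Appendix) gives $h_F(X)\ge-Cg$.

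Fix $g\ge2$ and $H\ge0$, and put
$$\eta=H/g+\log g .$$
From now on $X$ has genus $g$ and $h_F(X)\le H$. Let $\mathcal X$ be its minimal regular model over $S$, and let $\omega=\omega_{\mathcal X/S}$.

For each $\sigma:K\to\mathbb C$ we give $X_\sigma$ its hyperbolic metric of curvature $-1$. We metrize $\omega$ by the rule $\|dz\|=1-|z|^2$ on the unit disc covering $X_\sigma$, and call the result $\bar\omega$. For $s\in H^0(\mathcal X,\omega^a)$, let $\|s\|$ be the supremum of the norm of $s$ over all the $X_\sigma$.

Let $\rho$ be the minimum of $1$ and of the lengths of the closed geodesics on the $X_\sigma$. Put $\tau=\log(14/\rho)$, and let $\bar L$ be $\omega$ with the metric $e^{-\tau}\|\cdot\|$. Then
$$\bar L^2=\bar\omega^2+2d\tau(2g-2).\tag{1}$$

**Proposition 1.** *The degree of $\bar L$ on every effective divisor of $\mathcal X$ is non-negative, and $\bar L^2\ge0$.*

**1.2. Proof of Proposition 1.** We first compare our metric with that of Arakelov [A]. Let $\mu$ be the Arakelov probability measure on $X_\sigma$. Let $G$ be the Green function, with singularity $\log|z-z'|$ and mean zero for $\mu$.

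Center the uniformizing coordinate $z$ at a point $x$. The disc $|z|<r=\tanh(\rho/4)$ embeds in $X_\sigma$. Put $w=z/r$ and
$$u(w,w')=G(w,w')-\log|w-w'| ,$$
so that $\|dw\|_{\rm Ar}(x)=e^{-u(0,0)}$. Let $\nu$ be the uniform probability measure on $|w|=1/2$. The kernel $G$ is negative semi-definite, hence $\iint u\,d\nu\,d\nu\le\log2$.

The density of $\mu$ in the coordinate $w$ is a sum of squared moduli of holomorphic functions. It is thus subharmonic, and $\mu(|w|<s)\le s^2$ for $s\le1$. By Jensen's formula,
$$u(0,w')-\int u(w,w')\,d\nu(w)=\int_0^{1/2}\mu(|w|<s)\,\frac{ds}s\le\frac18 .$$
Applying this in both variables gives $u(0,0)\le\log 2+1/4<1$. Therefore $\|dz\|_{\rm Ar}(x)\ge r/e\ge\rho/14$, that is,
$$e^{-\tau}\|\cdot\|\le\|\cdot\|_{\rm Ar}.$$

For a semi-stable model, the Arakelov dualizing sheaf has non-negative degree on horizontal divisors ([F2], Th. 5). This remains true for $\mathcal X$ (see [Su]); we recall why.

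Let $\mathcal Y$ be the stable model over a finite extension $S'$ of $S$, and let $\mathcal N$ be the normalization of $\mathcal X\times_SS'$. Let $\mathcal Z$ be a regular model dominating both. Sections of $\omega_{\mathcal Y}^3$ are sections of $\omega_{\mathcal Z}^3$. The dualizing sheaf of $\mathcal N$ is contained in the pull-back of $\omega$, and $\mathcal N$ is normal, so they are also sections of the pull-back of $\omega^3$. They generate $\omega_{\mathcal Y}^3$. Hence, on $\mathcal Z$, the pull-back of $\omega$ exceeds that of $\omega_{\mathcal Y}$ by an effective vertical divisor, and the assertion follows.

Thus $\bar L$ has non-negative degree on horizontal divisors. The same holds on vertical ones, because $\mathcal X$ is minimal. As the curvature of $\bar L$ is positive, $\bar L^2\ge0$ by [Z], Th. 6.3. q.e.d.

**1.3.** Let $\Lambda=H^0(\mathcal X,\omega)$. By [LLR], Th. 3.1, the map from $H^1(\mathcal X,\mathcal O)$ to the Lie algebra of the Néron model has kernel and cokernel of equal length at every prime. By duality, $d\cdot h_F(X)$ is then the degree of $\det R\Gamma(\mathcal X,\omega)$ for the $L^2$-metric, up to $O(\log g)$. Moreover
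$$\widehat{\deg}\,\Lambda\ge d\cdot h_F(X)\ge-Cg .\tag{2}$$

We shall use the Noether formula of Deligne [D] and Saito [Sa] for a regular model:
$$12\,d\,h_F(X)=\bar\omega^2+\sum_{\mathfrak p}\delta_{\mathfrak p}\log N\mathfrak p-6\sum_\sigma\log{\det}'\Delta_\sigma+O(g).\tag{3}$$
Here $\Delta_\sigma$ is the hyperbolic Laplacian; the archimedean constant is written out in [Fr], Th. A. The integer $\delta_{\mathfrak p}$ is minus the Artin conductor:
$$\delta_{\mathfrak p}=(m_{\mathfrak p}-1)+(2g-b_{\mathfrak p})+{\rm Sw}_{\mathfrak p} .$$
In this formula $m_{\mathfrak p}$ is the number of components of the geometric fiber, $b_{\mathfrak p}\le2g$ is its first Betti number, and ${\rm Sw}_{\mathfrak p}\ge0$ is the Swan conductor. Thus $\delta_{\mathfrak p}\ge0$. If $\delta_{\mathfrak p}=0$, the fiber is irreducible with $b_{\mathfrak p}=2g$, hence smooth.

**Proposition 2.** *We have $1/\rho\ll g\eta$, $\tau\ll\eta$ and $\bar L^2\ll g\eta$. The sum of $\log N\mathfrak p$ over the primes of bad reduction is $O(g\eta)$.*

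**1.4. Proof of Proposition 2.** We use the standard consequence of the Selberg trace formula ([Bu], Ch. 9):
$$\Theta(t):={\rm Tr}\,e^{-t\Delta_\sigma}=(g-1)\kappa(t)+\theta(t).$$
The function $\kappa$ does not depend on the surface, and
$$\theta(t)=\frac{e^{-t/4}}{\sqrt{4\pi t}}\sum_\gamma\sum_{m\ge1}\frac{\ell(\gamma)\,e^{-m^2\ell(\gamma)^2/4t}}{2\sinh(m\ell(\gamma)/2)},$$
where $\gamma$ runs over the oriented primitive closed geodesics. Cutting the Mellin transform of $\Theta-1$ at $t=1$, we obtain
$$-\log{\det}'\Delta_\sigma=O(g)+\int_0^1\theta(t)\,\frac{dt}t+\int_1^\infty(\Theta(t)-1)\,\frac{dt}t .$$
Both integrals are non-negative. A geodesic of length $\ell\le1$ gives $\theta(t)\ge t^{-1/2}/C$ for $\ell^2\le t\le1$, so it contributes at least $(1/\ell-1)/C$. Hence (3) implies
$$\bar\omega^2+\sum_{\mathfrak p}\delta_{\mathfrak p}\log N\mathfrak p+\frac1{C\rho}\ll H+g .\tag{4}$$

By (1) and Proposition 1, $\bar\omega^2\ge-Cg\tau$. Therefore $1/\rho\ll H+g\log(14/\rho)$. An inequality $x\le u+v\log x$, with $x\ge1$ and $v\ge1$, implies $x\le2u+2v\log(2v)$. So $1/\rho\ll H+g\log g=g\eta$, and $\tau\ll\eta$. The other two assertions now follow from (1) and (4). q.e.d.

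**1.5.** We view $\Lambda$ as a $\mathbb Z$-lattice of rank $dg$, with the euclidean norm
$$|\alpha|^2=\sum_\sigma\frac i2\int_{X_\sigma}\alpha\wedge\bar\alpha .$$
Let $\lambda_1\le\dots\le\lambda_{dg}$ be its successive minima.

**Theorem 1.**

i) *For every $a\ge1$ and every non-zero $s\in H^0(\mathcal X,\omega^a)$,*
$$0\le\widehat{\deg}(\bar L\,|\operatorname{div}s)\le d(2g-2)\log\|s\|+Cag\eta .$$
*In particular $\log\|s\|\ge-Ca\eta$.*

ii) *For $1\le j\le dg$,*
$$-C\eta\le\log\lambda_j\le C\eta\,\frac{dg}{dg-j+1}.$$

iii) *There are $r=\lceil g/2\rceil+1$ forms $\alpha_1,\dots,\alpha_r\in\Lambda$, linearly independent over $K$, with $\log\|\alpha_i\|\ll\eta$.*

**1.6. Proof of Theorem 1.** Compute $a\bar L^2$ by means of the section $s$. The curvature of $\bar L$ is positive, of total mass $d(2g-2)$, and $\tau\ge0$. This gives
$$\widehat{\deg}(\bar L\,|\operatorname{div}s)\le a\bar L^2+d(2g-2)\log\|s\| .\tag{5}$$
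Assertion i) follows from Propositions 1 and 2.

The area of $X_\sigma$ is $4\pi(g-1)$. Together with the mean value inequality on the discs of 1.2, this gives
$$|\alpha|\ll\sqrt g\,\|\alpha\|,\qquad\|\alpha\|\ll\rho^{-1}|\alpha| .\tag{6}$$
So $\log\lambda_1\ge-C\eta$ by i) and Proposition 2. The logarithm of the covolume of $\Lambda$ is $-\widehat{\deg}\,\Lambda+O(g)$. By (2) and Minkowski's second theorem, $\sum_i\log\lambda_i\ll g\log g$. Bounding the terms with $i<j$ below by $-C\eta$, we get $(dg-j+1)\log\lambda_j\ll g\eta$. This is ii).

Finally take $j=d(r-1)+1$. Then $dg-j+1=d\lfloor g/2\rfloor$, so $\log\lambda_j\ll\eta$. Any $j$ vectors which are independent over $\mathbb Q$ span a $K$-space of dimension at least $r$. With (6) this proves iii). q.e.d.

## 2. A determinant estimate

**2.1.** Let $k\ge2$ be an integer and $Z=(Z_1,\dots,Z_k)$. Given a field $\Omega$, we say that points $y_1,\dots,y_n\in\Omega^k$ are *free* if the polynomials of degree less than $3k$ map onto
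$$\bigoplus_{i=1}^n\Omega[Z]/\mathfrak m_{y_i}^k .$$
Free points are distinct. The target has dimension $R=n\binom{2k-1}k$.

**Proposition 3.** *Assume $n\le2^k$. There is a non-zero polynomial $\Phi(y_1,\dots,y_n)$ with integer coefficients such that:*

i) *its degree is at most $3kR$, and the sum of the absolute values of its coefficients is at most $(8^kR)^R$;*

ii) *$\Phi^2$ is symmetric in $y_1,\dots,y_n$;*

iii) *over any field, points at which $\Phi$ does not vanish are free.*

**2.2. Proof of Proposition 3.** The matrix of the above map has $R$ rows. Its entries are divided derivatives of monomials, that is, monomials of degree less than $3k$ with an integer coefficient at most $8^k$. Permuting the points permutes the rows. So it is enough to find one free configuration in characteristic zero, and to take for $\Phi$ a maximal minor which does not vanish on it.

Take $n$ distinct points of $\{0,1\}^k$, with ideal $I$. A monomial $Z^b$ of degree at least $3k$ satisfies $\sum\lfloor b_j/2\rfloor\ge k$, so it is divisible by a product of $k$ squares $Z_j^2$. As $Z_j^2-Z_j\in I$, it is congruent modulo $I^k$ to a polynomial of smaller degree. By induction on the degree and the Chinese remainder theorem, these points are free. q.e.d.

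**2.3.** Let $\mathfrak p$ be a prime of $\mathcal O_K$, with residue field $\mathbb F$. Let $\Sigma\subset\overline{\mathbb F}^k$ be a finite set of free points, stable under the Galois group of $\mathbb F$. We say that $y\in\overline K^k$ *lies above* $\Sigma$ if two conditions hold: $K(y)/K$ is unramified at $\mathfrak p$, and at every place of $K(y)$ dividing $\mathfrak p$ the point $y$ is integral and reduces into $\Sigma$.

**Proposition 4.** *Let $B\ge0$ and assume $\log N\mathfrak p>100\,d\,(B+1)$. Then at most $2^{6k}$ points $y\in\overline K^k$ with $h(y)\le B$ lie above $\Sigma$.*

There is no condition on the degree of these points.

**2.4. Proof of Proposition 4.** Let $\mathcal O$ be the localization of $\mathcal O_K$ at $\mathfrak p$. Let $J\subset\mathcal O[Z]$ be the ideal of polynomials whose reduction vanishes on $\Sigma$. If $y$ lies above $\Sigma$ and $P\in J^m$, then $P(y)$ is divisible by $\mathfrak p^m$ at every place dividing $\mathfrak p$.

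The $\mathcal O$-module $\mathcal O[Z]/J^k$ is finite. Since $\Sigma$ is free, Nakayama's lemma shows that it is generated by the polynomials of degree less than $3k$. So every monomial of degree $3k$ is the leading form of an element of $J^k$.

Let $m$ be a multiple of $k$. Taking products, we see that every monomial of degree at least $3m$ is the leading form of an element of $J^m$. By induction on the degree,
$$\mathcal O[Z]=\mathcal O[Z]_{<3m}+J^m .\tag{7}$$

Let $Y$ be a non-empty finite set of points as in the statement. Let $\varphi(e)$ be the dimension of the space of $\overline K$-valued functions on $Y$ given by polynomials of degree less than $e$. We have
$$\min(e,\#Y)\le\varphi(e)\le2^{e+k}.\tag{8}$$
For the first inequality, use the powers of a linear form which is injective on $Y$. We claim that
$$\varphi(48m)<2\,\varphi(3m)\tag{9}$$
for every positive multiple $m$ of $k$.

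Suppose on the contrary that $N=\varphi(48m)\ge2\varphi(3m)$. Choose $N$ points of $Y$ and $N$ monomials of degree less than $48m$ such that the determinant $\mathcal D$ of their values is not zero. The columns are indexed by the monomials.

Fix a place dividing $\mathfrak p$. By (7), each column is the sum of two integral columns. The first is given by a polynomial of degree less than $3m$, and the second is divisible by $\mathfrak p^m$. The columns of the first kind span a space of dimension at most $N/2$. Expanding by multilinearity, we find that every non-zero term involves at least $N/2$ columns of the second kind. So $\mathcal D$ is divisible by $\mathfrak p^{m\lceil N/2\rceil}$.

At the other places we bound $\mathcal D$ row by row. The product formula gives
$$\frac{mN}{2d}\log N\mathfrak p\le48mNB+\log N!\,.$$
By (8), $N\le2^{49m}$, so $\log N!\le34mN$. Hence $\log N\mathfrak p\le d(96B+68)$, against the hypothesis. This proves (9).

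Iterating (9) $2k$ times from $m=k$, we get
$$\varphi(3k\cdot2^{8k})\le2^{2k}\varphi(3k)\le2^{6k}.$$
The first inequality in (8) now forces $\#Y\le2^{6k}$. q.e.d.

## 3. Short equations

**3.1.** We return to the curve $X$, and fix
$$k=\lceil\log_2(2g)\rceil .$$
Then $2g\le2^k<4g$. For $n\le2g$, the number $R$ of 2.1 is at most $(4g)^3$.

**Proposition 5.** *There exist $\alpha,\beta\in\Lambda$ and $s_1,\dots,s_k\in H^0(\mathcal X,\omega^{21})$, all of norm at most $e^{C\eta}$, such that the functions*
$$t=\alpha/\beta,\qquad z=(s_1/\beta^{21},\dots,s_k/\beta^{21})$$
*have the following properties.*

i) *The degree $n$ of $t$ satisfies $g/2\le n\le2g-2$.*

ii) *Let $\iota_1,\dots,\iota_n$ be the embeddings of $K(X)$ over $K(t)$ into an algebraic closure. Then*
$$\psi=\Phi(\iota_1z,\dots,\iota_nz)^2$$
*is a non-zero element of $K(t)$, of degree at most $g^{C}$.*

By ii), the points $\iota_lz$ are distinct, so $K(X)=K(t,z)$. Thus $X$ is birational over $K$ to the closure $\Gamma\subset\mathbb A^{k+1}$ of the image of $(t,z)$. All the coordinates are of the form $s/\beta^{21}$, so $\deg\Gamma\le42g$.

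**3.2. Proof of Proposition 5.** Let $F=K(X)$. Let $V$ be the $K$-span of the forms $\alpha_1,\dots,\alpha_r$ of Theorem 1, and let $\beta=\alpha_1$. As in [S], Prop. 5, we shall use the fact that a non-zero polynomial of degree at most $e$ does not vanish on all of $\{0,\dots,e\}^m$.

*The function $t$.* There is a combination $\alpha$ of the $\alpha_i$, with coefficients in $\{0,\dots,2g\}$, which has at each zero of $\beta$ the smallest order of vanishing occurring in $V$. If $E$ is the polar divisor of $t=\alpha/\beta$, then $V/\beta\subset H^0(X,E)$. So $n=\deg E\ge r-1\ge g/2$, which gives i).

Choose $c\in K$ such that the fiber $t=c$ is reduced. An element of $H^0(X,E)$ vanishing on this fiber is a constant multiple of $t-c$. Hence $V/\beta$ contains $r-1$ functions whose restrictions to the fiber are linearly independent. They are independent over $K(t)$, since a relation with coprime polynomial coefficients could be evaluated at $t=c$.

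*A short basis of $F$ over $K(t)$.* Put
$$W=\beta\,d\alpha-\alpha\,d\beta=\beta^2\,dt .$$
Using a local generator of $\omega$ and the canonical map $\Omega^1_{\mathcal X/S}\to\omega$, one sees that $W\in H^0(\mathcal X,\omega^3)$. Cauchy's inequality on the unit disc gives $\|W\|\ll\|\alpha\|\,\|\beta\|$.

Let $A\subset F$ be the $K(t)$-span of the functions $\alpha_i/\beta$ and $W/\beta^3=dt/\beta$. It contains $1$, and $\dim A\ge r-1>n/4$.

The space $A$ generates $F$ over $K(t)$. Indeed, the field it generates contains the functions $\alpha_i/dt$. So the $\alpha_i$ are pull-backs of rational forms on the corresponding quotient curve, and these forms are regular because their pull-backs are. The quotient thus has genus at least $r>(g+1)/2$. By the Hurwitz formula it is $X$ itself.

We now use the linear Kneser theorem of Hou, Leung and Xiang [HLX]. It states that non-zero subspaces $U,U'$ of a finite separable field extension satisfy
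$$\dim UU'\ge\dim U+\dim U'-\dim{\rm Stab}(UU').$$
Here $UU'$ is the span of the products, and ${\rm Stab}(U)$ is the subfield $\{x:xU\subset U\}$.

Suppose that $A^7\ne F$. Then $F_0={\rm Stab}(A^7)$ is a proper subfield of $F$, so it does not contain $A$. Therefore $A'=F_0A$ satisfies $\dim A'\ge2\dim F_0$. The stabilizer of $A'^j$ is $F_0$ for $1\le j\le7$, and $A'^7=A^7$. Applying the theorem six times gives $\dim A^7\ge4\dim A'>n$, which is absurd.

So $A^7=F$. Consequently $F$ has a basis $u_1,\dots,u_n$ over $K(t)$ made of products of seven of the given generators of $A$. Each $\beta^{21}u_i$ lies in $H^0(\mathcal X,\omega^{21})$ and has norm at most $e^{C\eta}$.

*The functions $z_j$.* Put $z_j=\sum_ic_{ji}u_i$. The matrix $(\iota_lu_i)$ is invertible. So $\Phi(\iota_1z,\dots,\iota_nz)$ is a non-zero polynomial in the $c_{ji}$, of degree at most $3kR$. Choose integers $0\le c_{ji}\le3kR$ at which it does not vanish. Then $s_j=\beta^{21}z_j$ has norm at most $e^{C\eta}$.

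By symmetry $\psi\in K(t)$. The poles of the $z_j$ are bounded by $21\operatorname{div}\beta$, so $\psi$ has at most $6kR\cdot21(2g-2)$ poles, counted with multiplicity. q.e.d.

**3.3.** We keep the notation of 3.1.

**Theorem 2.** *There are polynomials $P_1,\dots,P_k\in\mathcal O_K[T,Z_1,\dots,Z_k]$ such that:*

i) *each $P_i$ has degree $O(\log g)$ and has $O(g\log g)$ non-zero coefficients;*

ii) *all conjugates of these coefficients have absolute value at most $\exp(C\eta\log g)$;*

iii) *the $P_i$ vanish on $\Gamma$, and $\det(\partial P_i/\partial Z_j)$ does not vanish identically on $\Gamma$.*

*In particular $X$ is birational to a reduced irreducible component of the scheme $P_1=\dots=P_k=0$. These equations have total binary length $O((H+g\log g)\log^3g)$.*

**3.4. Proof of Theorem 2.** Put $\ell=504k$ and $N=2\ell n$. Let $\mathcal P$ be the $K$-span of the monomials $T^iZ^b$ with $i\le\ell$ and $|b|<3k$. The image of $\mathcal P$ in $F$ lies in the space of functions with poles bounded by $\ell E+21(3k-1)\operatorname{div}\beta$. Since $g\le2n$, its dimension is at most
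$$\ell n+126kg\le3N/4 .$$

Take any $N$ of these monomials. Combine them with coefficients in $\mathcal O_K$ whose conjugates are at most $B$ in absolute value. For $B\ge C$ there are at least $(B/C)^{dN}$ such combinations.

After multiplication by $\beta^a$, with $a=\ell+63k$, their values at $(t,z)$ become elements of $H^0(\mathcal X,\omega^a)$ of norm at most $Be^{Ca\eta}$. They lie in a real subspace of dimension at most $3dN/4$. By Theorem 1 i), distinct values are at distance at least $e^{-Ca\eta}$. A comparison of volumes shows that there are at most $(Be^{Ca\eta})^{3dN/4}$ values.

If $\log B$ is a large enough multiple of $a\eta$, two combinations have the same value. So any $N$ monomials satisfy a non-trivial relation on $\Gamma$ with the properties i) and ii). Let $\mathcal R\subset\mathcal P$ be the span of all such relations. No $N$ monomials are independent modulo $\mathcal R$, hence
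$$\dim\mathcal P/\mathcal R<N .\tag{10}$$

Suppose that the vectors $(\partial P/\partial Z_j)(t,z)$, for $P\in\mathcal R$, do not span $F^k$. Then there is a non-zero $v\in F^k$ such that $\mathcal R$ is killed by the map
$$\pi:P\longmapsto\Big(P(t,z),\ \sum_jv_j\,\frac{\partial P}{\partial Z_j}(t,z)\Big)\in F^2 .$$
The points $\iota_lz$ are free and $k\ge2$. Extending scalars to the algebraic closure of $K(t)$, we deduce that the images of the $Z^b$ with $|b|<3k$ span $F^2$ over $K(t)$. Choose $2n$ of them which form a basis, and multiply them by $1,T,\dots,T^\ell$. This gives $\dim\pi(\mathcal P)\ge2n(\ell+1)>N$, contradicting (10).

So $k$ of our relations satisfy iii). q.e.d.

## 4. The number of curves

**4.1.** For each curve $X$ as in 1.1 we fix the forms of Proposition 5. Call an integer $c$ *good* if it is not a branch value of $t$, nor the value of $t$ at a zero of $\beta$, nor a zero or a pole of $\psi$. At most $g^C$ integers are not good. For good $c$, the fiber $t=c$ consists of $n$ distinct points $y_1,\dots,y_n\in X(\overline K)$ at which $\beta$ does not vanish, and
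$$\psi(c)=\Phi(z(y_1),\dots,z(y_n))^2\ne0 .$$

We can therefore fix an even integer $M$, independent of $X$, such that
$$8\cdot2^{6k}(42g)^2\le M\le g^C\tag{11}$$
and such that, for each $X$, at least half of the integers in $[1,M]$ are good. For each $X$ we choose a set $\mathcal C(X)$ of $M/2$ good integers in this interval.

Let $\mathfrak p$ be a prime of good reduction, with residue field $\mathbb F$. We denote reduction modulo $\mathfrak p$ by a tilde. The *residual datum* of $X$ at $\mathfrak p$ is the isomorphism class over $\mathbb F$ of
$$(\tilde X,\tilde\alpha,\tilde\beta,\tilde s_1,\dots,\tilde s_k).$$
For each integer $c$, it determines the Galois-stable set
$$\Sigma_c=\{\tilde z(x):\ x\in\tilde X(\overline{\mathbb F}),\ \tilde\beta(x)\ne0,\ \tilde\alpha(x)=c\tilde\beta(x)\},$$
where $\tilde z_j=\tilde s_j/\tilde\beta^{21}$.

**Proposition 6.** *There are constants $C_1$ and $C_2$, depending only on $K$, with the following property. For each $X$ there is a prime $\mathfrak p$ of good reduction such that:*

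i) *its residue characteristic $p$ satisfies $2g<p\le e^{C_2\eta}$ and $\log p>100\,d\,(C_1\eta+1)$;*

ii) *for every $c\in\mathcal C(X)$, the set $\Sigma_c$ is free, and there is a point $y_c$ with $t(y_c)=c$ such that $z(y_c)$ lies above $\Sigma_c$ and $h(z(y_c))\le C_1\eta$.*

**4.2. Proof of Proposition 6.** Let $c\in\mathcal C(X)$. By (11), $\log\|\alpha-c\beta\|\ll\eta$. So Theorem 1 i) gives
$$\widehat{\deg}(\bar L\,|\operatorname{div}(\alpha-c\beta))\ll g\eta .\tag{12}$$
By Proposition 1, every component of this divisor contributes non-negatively.

Let $h_{\bar L}$ be the absolute height attached to $\bar L$. It is at least the height attached to $\bar\omega$. By (12), $\sum_ih_{\bar L}(y_i)\ll g\eta$. The coordinates of $z$ are quotients of sections of $\omega^{21}$ of norm at most $e^{C\eta}$, hence $h(z(y))\le21\,h_{\bar L}(y)+C\eta$. Therefore
$$\sum_{i=1}^nh(z(y_i))\ll g\eta .\tag{13}$$
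As $n\ge g/2$, one of the $y_i$, call it $y_c$, satisfies $h(z(y_c))\le C_1\eta$.

We now exclude four kinds of primes $\mathfrak p$.

a) The primes of bad reduction. There are $O(g\eta)$ of them, by Proposition 2.

b) The other primes for which $\tilde\alpha=c\tilde\beta$. Each contributes $(2g-2)\log N\mathfrak p$ to (12), so there are $O(\eta)$ of them.

c) The primes such that, at some place dividing $\mathfrak p$, the form $\beta$ does not generate $\omega$ at the reduction of some $y_i$. Let $\varepsilon:\operatorname{Spec}\mathcal O_{K(y_i)}\to\mathcal X$ extend $y_i$. The logarithm of the index of $\varepsilon^*\beta$ in $\varepsilon^*\omega$ is at most
$$[K(y_i):\mathbb Q]\,(h_{\bar L}(y_i)+\log\|\beta\|).$$
Summing over the closed points of the fiber, we find $O(g\eta)$ such primes.

d) The primes at which $\psi(c)$ is not a unit. By Proposition 3 i) and (13), $h(\psi(c))\ll g^C\eta$. So there are $O(g^C\eta)$ of them.

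When $c$ runs over $\mathcal C(X)$, we exclude in all $O(g^C\eta)$ primes. If $C_2$ is large enough, Chebyshev's estimate provides more rational primes than this between $e^{C_2\eta}/2$ and $e^{C_2\eta}$, and they all satisfy i). Choose $\mathfrak p$ above one of them, and not excluded.

Fix $c\in\mathcal C(X)$ and a place of $\overline K$ dividing $\mathfrak p$. By c) the points $z(y_i)$ are integral. By d) their reductions are free, and in particular distinct. The inertia group permutes the $z(y_i)$ without changing their reductions, so it fixes each of them.

These reductions belong to $\Sigma_c$. Conversely, $\operatorname{div}(\alpha-c\beta)$ is flat at $\mathfrak p$ by b). So a zero $x$ of $\tilde\alpha-c\tilde\beta$ is the reduction of a zero $y$ of $\alpha-c\beta$. If $\tilde\beta(x)\ne0$, then $\beta(y)\neq0$, and $y$ is one of the $y_i$. Hence $\Sigma_c$ is exactly the set of reductions of the $z(y_i)$. This proves ii). q.e.d.

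**4.3.** We attach to each $X$ a prime as in Proposition 6, together with its residual datum at that prime.

**Theorem 3.** *Among the curves of genus $g$ over $K$ with $h_F\le H$, at most $2^{14}g^6$ pairwise non-isomorphic ones have the same prime and the same residual datum.*

**4.4. Proof of Theorem 3.** Consider $m$ such curves. They have the same sets $\Sigma_c$. Put $P=2^{6k}$ and $D=42g$. By Propositions 4 and 6, for each $c$ the points $z(y_c)$ coming from these curves take at most $P$ different values.

To each curve associate the set
$$\mathcal A(X)=\{(c,z(y_c)):c\in\mathcal C(X)\}\subset\Gamma(\overline K).$$
These sets have $M/2$ elements each, and their union has at most $MP$ elements. Non-isomorphic curves $X$ give distinct geometrically irreducible curves $\Gamma$, of degree at most $D$. By Bézout's inequality, two of our sets therefore meet in at most $D^2$ points.

Let $\nu(x)$ be the number of these sets which contain $x$. The Cauchy–Schwarz inequality gives
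$$\Big(\frac{mM}2\Big)^2\le MP\sum_x\nu(x)^2\le MP\Big(\frac{mM}2+m^2D^2\Big).$$
Since $PD^2\le M/8$ by (11), it follows that $m\le4P\le2^{14}g^6$. q.e.d.

**4.5.** To count the residual data we need the following bound. The argument is the one used by de Jong and Katz [JK].

**Proposition 7.** *Let $\mathbb F$ be a field with $q$ elements, of characteristic $p>2g$. There are at most $(qg)^{Cg}$ isomorphism classes of curves of genus $g$ over $\mathbb F$.*

**4.6. Proof of Proposition 7.** The quotient of two independent regular differentials is a map to $\mathbb P^1$, defined over $\mathbb F$, of degree $n\le2g-2<p$. It is separable, and its monodromy group has order prime to $p$. The direct image of its ramification divisor is a divisor $\sum b_x[x]$ of degree $b=2g-2+2n\le6g$. For given $n$, there are at most $q^{b+1}$ such divisors over $\mathbb F$.

Fix this divisor. Over $\overline{\mathbb F}$, the prime-to-$p$ fundamental group of its complement is topologically generated by one inertia generator at each point $x$ ([SGA], XIII, 2.12). The generator at $x$ acts on the fiber by a product of $b_x$ transpositions. So there are at most $n^{2b}$ covers over $\overline{\mathbb F}$. Each of them has at most $n$ automorphisms, and hence at most $n$ forms over $\mathbb F$. q.e.d.

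**4.7.** We can now prove the main result.

**Theorem 4.** *There is a constant $C$, depending only on $K$, such that for all $g\ge2$ and $H\ge0$,*
$$N_K(g,H)\le\exp\big(C\,(H+g\log g)\log g\big).$$
*Furthermore $N_K(g,H)\ge e^{2H}$ when $H\ge Cg\log g$.*

**4.8. Proof of Theorem 4.** There are at most $e^{C\eta}$ choices for $\mathfrak p$, and $q=N\mathfrak p\le e^{C\eta}$. By Proposition 7 there are at most $e^{Cg\eta}$ choices for $\tilde X$. Given $\tilde X$, there are at most
$$q^{2g+41(g-1)k}\le e^{Cg\eta\log g}$$
choices for the forms $\tilde\alpha,\tilde\beta,\tilde s_1,\dots,\tilde s_k$. Since $g\eta=H+g\log g$, the upper bound follows from Theorem 3.

For the lower bound, let $B\ge4g$ be an integer. Consider the curves $y^2=f(x)$ with
$$f=x^{2g+1}+x^{2g-1}+a_{2g-2}x^{2g-2}+\dots+a_0,\qquad a_i\in\{1,\dots,B\}.$$
When the other coefficients are fixed, at most $2g$ values of $a_0$ give a multiple root. So at least $B^{2g-1}/2$ of these polynomials are separable.

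An isomorphism between two such curves induces a homography between their branch loci. There are $2g+2$ choices for the branch point sent to infinity. After this choice, the normalization of $f$ leaves at most two possibilities. We thus obtain at least $B^{2g-1}/(8g+8)$ isomorphism classes.

The forms $x^i\,dx/2y$, with $0\le i<g$, are a basis of the sections of the dualizing sheaf of the Weierstrass model. Their span over $\mathcal O_K$ therefore contains $\Lambda$. For $u=\sum u_ix^i$, the square of the $L^2$-norm of $u\,dx/2y$ is
$$\frac12\int_{\mathbb C}\frac{|u|^2}{|f|}\ \ge\ \frac1{(4g+4)B}\int_{|x|<1}|u|^2\ \ge\ \frac1{Cg^2B}\sum|u_i|^2 .$$
By (2), it follows that $h_F(X)\le\frac g2\log(Cg^2B)$.

Take for $B$ the integral part of $e^{2H/g}/(Cg^2)$. When $H/(g\log g)$ is large enough, we have $B\ge4g$ and
$$\log N_K(g,H)\ge(4-2/g)H-Cg\log g\ge2H .$$
q.e.d.

**4.9.** Summing over $g$ for the upper bound, and taking $g=2$ for the lower bound, we obtain:

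**Corollary 1.** *For $T\ge C$, the number of isomorphism classes of curves $X$ over $K$ with $2\le g(X)\le T$ and $h_F(X)\le T$ lies between $e^{2T}$ and $\exp(CT\log^2T)$.*

**4.10.** Arithmetic surfaces may also be ordered by the self-intersection of their dualizing sheaf.

**Corollary 2.** *Let $g\ge2$ and $T\ge0$. Up to isomorphism, there are at most*
$$\exp\big(C(T+g\log g)\log g\big)$$
*minimal regular arithmetic surfaces of genus $g$ over $S$ with $\bar\omega^2\le T$ for the hyperbolic metric.*

Indeed, let $X$ be the generic fiber of such a surface. Put $H=\max(h_F(X),0)$ and $u=H+g\log g$. By Proposition 2, $\tau\ll\log u$. So $\bar L^2\ll T+g\log u$ by (1). Then (5) and (6) give
$$\log\lambda_1\ge-C(T/g+\log u).$$
The covolume of $\Lambda$ is at least $(\lambda_1/C\sqrt g)^{dg}$. By (2), we get $u\ll T+g\log g+g\log u$. As in 1.4, this implies $u\ll T+g\log g$, and Theorem 4 applies. q.e.d.
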